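\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rel}{rel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\newtheorem*{convention}{Convention}

\title{Large Affine Manifolds with Zero Lyapunov Exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

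\begin{document}
\maketitle

\begin{abstract}
We prove that an orbit closure of genus $g$ translation surfaces with a zero Lyapunov exponent and dimension greater than $(7g-1)/4$ is a locus of covers of a lower genus orbit closure which already has a zero exponent. For $g\geq 32$ we determine the largest orbit closures with a zero exponent: they have dimension $2g-8$ and consist of double covers of the Eierlegende Wollmilchsau. Both results follow from a sharp inequality relating the rank and REL of an orbit closure to the factors of its Hodge bundle. The same inequality shows that, for $g\geq4$, every orbit closure of dimension greater than $2g$ is a component of a stratum or a locus of holonomy double covers of a stratum of quadratic differentials.
\end{abstract}

\tableofcontents

\section{Introduction}

The Kontsevich--Zorich cocycle has no zero Lyapunov exponents over a stratum of Abelian or quadratic differentials \cite{Forni02,Trevino}. Over smaller orbit closures this can fail. The first example was the Eierlegende Wollmilchsau in genus three \cite{Forni06}, and many more have been built from branched covers, e.g.\ \cite{FMZ,GH,AWgem}. Filip \cite{FilipZero} determined the monodromy groups that produce zero exponents. His theorem does not say which orbit closures have these groups.

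That question has been answered in genus three. Aulicino \cite{Aulicino} proved that an orbit closure in genus three with a zero exponent is a Teichm\"uller curve, and Aulicino, Benirschke and Norton \cite{ABN} proved that it is the Eierlegende Wollmilchsau. The case where all non-trivial exponents vanish is also settled, see \cite{MollerST,AN}. In higher genus, the theorem of Apisa and Wright \cite{AW} implies that an orbit closure with a zero exponent has rank at most $(g+1)/2$, and hence dimension at most $3g-2$.

The goal of this paper is to describe the large orbit closures with a zero exponent in arbitrary genus. Zero exponents pass to translation covers, and the branch points of a cover can be moved freely. So large examples exist for a trivial reason, and Aulicino's theorem has no literal analogue. We show that above an explicit threshold this is the only reason. All dimensions are complex, so a Teichm\"uller curve has dimension two.

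\begin{theorem}\label{Descent}
Let $\cM$ be an affine manifold in genus $g$ with a zero Lyapunov exponent. If
$$\dim\cM>\frac{7g-1}{4},$$
then $\cM$ is a locus of covers of a lower genus affine manifold with a zero Lyapunov exponent. If $\cM$ has non-trivial Forni subspace, then the same conclusion holds when $\dim\cM>(3g+1)/2$.
\end{theorem}

The Eierlegende Wollmilchsau reappears in the extremal case.

\begin{theorem}\label{Extremal}
Let $\cM$ be an affine manifold in genus $g\geq32$ with a zero Lyapunov exponent. Then $\dim\cM\leq 2g-8$. Equality holds if and only if $\cM$ is a component of the locus of double covers of surfaces in the orbit of the Eierlegende Wollmilchsau, branched over $2g-10$ arbitrary regular points. If $\cM$ has non-trivial Forni subspace, then $g\geq18$ suffices.
\end{theorem}

\begin{corollary}\label{FiniteList}
For every $k\geq1$ there is a finite list of affine manifolds with zero exponents that has the following property. For every $g$, every affine manifold in genus $g$ with a zero exponent and dimension at least $2g-k$ either lies in a member of the list or consists of covers of surfaces in a member of the list.
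\end{corollary}

These results come from an inequality that makes no reference to Lyapunov exponents. A \emph{factor} of $\cM$ is an irreducible summand of the complex cohomology bundle orthogonal to the tangent space. It \emph{descends} if it is pulled back by a translation covering of degree at least two. Precise definitions are in Section \ref{Prelim}.

\begin{theorem}\label{Inequality}
Let $\cM$ be an affine manifold in genus $g\geq4$ of rank at most $(g+1)/2$. If $V$ is a factor of $\cM$ that does not descend, then
$$\rank\cM+\rel\cM\ \leq\ g+\min\big(\dim V^{1,0},\,\dim V^{0,1}\big).$$
Equality occurs in every odd genus $g\geq5$.
\end{theorem}

\begin{corollary}\label{BigDim}
An affine manifold in genus $g\geq4$ of dimension greater than $2g$ is a component of a stratum, or a locus of all holonomy double covers of surfaces in a stratum of quadratic differentials.
\end{corollary}

We do not obtain a full classification. Our results say nothing about Teichm\"uller curves or other small orbit closures, and we do not know the best constant in Theorem \ref{Descent}. Example \ref{Triple} shows that $7/4$ cannot be replaced by a number less than $4/3$.

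\begin{question}
Does Theorem \ref{Descent} hold with the threshold $4(g-1)/3$?
\end{question}

In genus three this is exactly Aulicino's theorem.

The proof does not use cylinder diagrams, whose number grows too quickly with the genus. Instead we change the one-form. A factor with a zero exponent contains a holomorphic one-form $\eta$ whose periods are constant along a subvariety of $\cM$ of small codimension. This subvariety is a family of REL deformations of $\eta$. The tangent bundle of $\cM$ splits the Hodge structure along the family, and the splitting imposes linear conditions on the velocities of the zeros of $\eta$. We count these conditions with the linear version of Kneser's addition theorem due to Mirandola and Z\'emor \cite{MZ}. Either the family has dimension at most $g$, or it contains a deformation that moves only branch points of a covering.

Several ingredients are borrowed. Families of Jacobians with extra endomorphisms were studied by Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}, who bound their dimension by $2g-2$ and find coverings in the extremal case. Theorem \ref{Isoperiodic} below is in the same spirit. Lemma \ref{Covering} is a Castelnuovo--de Franchis argument, of the kind used for fibred surfaces in \cite{BGN}. Lemma \ref{LowGonality} is a normal bundle count in the style of \cite{AC}. The theorems of \cite{FilipZero,AW,ABN} are used in an essential way.

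\section{Outline of Results}

This section fixes notation and reduces everything to Theorem \ref{Isoperiodic}, which concerns families of Riemann surfaces. That theorem is proven in Sections \ref{IsoSect} and \ref{CountSect}.

\subsection{Preliminaries}\label{Prelim}

\noindent\textbf{Affine Manifolds:} An \emph{affine manifold} $\cM$ is a $\mathrm{GL}_2^+(\bR)$-orbit closure in a stratum of genus $g$ translation surfaces without marked points. It is linear in period coordinates, carries a natural ergodic measure, and is algebraic \cite{EM,EMM,FilipAlg}. Let $T\subset H^1(X,\bR)$ be the image of its real tangent space in absolute cohomology. Then $T$ is symplectic \cite{AEM}, and the class of $\omega$ lies in $T_\bC$. Write
$$r=\rank\cM=\tfrac12\dim T,\qquad \rel\cM=\dim\cM-2r.$$
On the universal cover $\widetilde\cM$ the surfaces are marked. We therefore identify their cohomology groups, and we have a holomorphic map from $\widetilde\cM$ to Teichm\"uller space $\cT_g$.

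\medskip
\noindent\textbf{Factors:} Let $G$ be the identity component of the Zariski closure of the monodromy group. Both $T$ and its symplectic complement $T^\perp$ are Hodge substructures at every point. Moreover, $T^\perp_\bC$ is a direct sum of irreducible representations $V$ of $G$, each of which satisfies $V=V^{1,0}\oplus V^{0,1}$ at every point \cite{Deligne,FilipSS}. We call any such $V$ a \emph{factor}. The conjugate $\overline V$ is also a factor, and either $\overline V=V$ or $\overline V\cap V=0$. The Forni subspace of \cite{AEM} is non-trivial exactly when $G$ acts through a compact group on some factor.

\begin{theorem}[\cite{FilipZero}]\label{Filip}
There are no zero exponents in $T$. If a factor $V$ has a zero exponent, then either $G$ acts on $V$ through a compact group, or $V=V_0\otimes V_1$, where $G$ acts on $V_1$ through a compact group and $V_0$ is one of the following representations of a non-compact simple factor of $G$.
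\begin{itemize}
\item[(a)] The standard representation of $\mathfrak{su}(p,q)$ with $p>q$, or its dual.
\item[(b)] The standard representation of $\mathfrak{so}^*(2n)$ with $n$ odd.
\item[(c)] The exterior power $\bigwedge^k\bC^{p+1}$ of $\mathfrak{su}(p,1)$ with $2\leq k\leq p-1$.
\end{itemize}
\end{theorem}

The period map takes values in a single orbit of $G(\bR)$. Hence $V^{1,0}$ is constant in the compact case. In the other cases $V^{1,0}=V_0^{1,0}\otimes V_1$, where $V_0^{1,0}$ is given by a holomorphic map from $\widetilde\cM$ to the symmetric domain of the non-compact factor.

\medskip
\noindent\textbf{Covers:} A \emph{translation covering} $\pi:(X,\omega)\to(Y,\omega_Y)$ is a non-constant holomorphic map with $\pi^*\omega_Y=\omega$. We say that $\cM$ is a \emph{locus of covers} of $\cM'$ of degree $e\geq2$ if every surface in $\cM$ has a translation covering of degree $e$ onto a surface in $\cM'$. A cover is determined up to finitely many choices by its base and its branch points. So if $\cM'$ lies in genus $h\geq2$, the Riemann--Hurwitz formula gives
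\begin{equation}\label{RH}
\dim\cM\leq\dim\cM'+2g-2-e(2h-2).
\end{equation}
A factor $V$ \emph{descends} if almost every $(X,\omega)\in\widetilde\cM$ has a translation covering $\pi$ of degree at least two with $V\subset\pi^*H^1(Y,\bC)$. This holds for $V$ if and only if it holds for $\overline V$.

\medskip
\noindent\textbf{Classification Results:} We use the following three theorems.

\begin{theorem}[\cite{AW} Thm.\ 1.1]\label{HighRank}
If $r\geq g/2+1$, then $\cM$ is a component of a stratum, or the locus of all holonomy double covers of surfaces in a stratum of quadratic differentials.
\end{theorem}

\begin{theorem}[\cite{Forni02,Trevino}]\label{Strata}
The loci in the conclusion of Theorem \ref{HighRank} have no zero exponents.
\end{theorem}

\begin{theorem}[\cite{Bainbridge,ABN}]\label{LowGenus}
The only affine manifold in genus at most three with a zero exponent is the orbit of the Eierlegende Wollmilchsau.
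\end{theorem}

\subsection{Proofs of the Main Theorems}

\begin{definition}
A \emph{split isoperiodic family} consists of a connected complex submanifold $B\subset\cT_g$, a non-zero cohomology class $\eta$, and a symplectically orthogonal decomposition $H^1(X,\bR)=A\oplus A'$, such that
\begin{itemize}
\item $A\neq0$, $\ \dim A'\geq g-1$, and $\eta\in A'_\bC$,
\item for all $b\in B$, the class $\eta$ is holomorphic on $X_b$, and $A$ and $A'$ are Hodge substructures of $H^1(X_b,\bR)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{Isoperiodic}
Let $B$ be a split isoperiodic family in genus $g\geq4$. Assume that $\dim B>g$, or that $g=4$ and $\dim B>3$. Then for $b$ in a dense subset of $B$, there is a holomorphic map $\pi:X_b\to Y$ of degree at least two such that $A_\bC+\bC\eta\subset\pi^*H^1(Y,\bC)$.
\end{theorem}

To apply this theorem we need a class that stays holomorphic along a large subvariety. Given a class $\eta$, let $Z(\eta)\subset\widetilde\cM$ be the analytic set on which $\eta$ is holomorphic. For a factor $V$, let $c(V)$ be the least integer $c$ with the following property: every $x\in\widetilde\cM$ lies on a component of $Z(\eta)$ of codimension at most $c$, for some non-zero $\eta\in V\cup\overline V$.

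\begin{lemma}\label{Codim}
Every factor satisfies $c(V)\leq\min(\dim V^{1,0},\dim V^{0,1})$. If $G$ acts on $V$ through a compact group, then $c(V)=0$. If $V$ has a zero exponent, then $2c(V)+1\leq g-r$.
\end{lemma}

\begin{proof}
After conjugating, assume that $\dim V^{1,0}\geq\dim V^{0,1}$. For non-zero $\eta\in V^{1,0}_x$, the set $Z(\eta)$ is the zero locus of a holomorphic section of $V/V^{1,0}$. This proves the first claim. In the compact case $V^{1,0}$ is constant, so $Z(\eta)=\widetilde\cM$. Since $g-r\geq1$, the last claim also holds in this case.

It remains to treat cases (a)--(c) of Theorem \ref{Filip}. Recall that $\dim T^\perp=2(g-r)$. If $V\neq\overline V$, then $\dim V\leq g-r$. If $V=\overline V$, then $\dim V\leq2(g-r)$, and either $V_0$ is of real type or $\dim V_1\geq2$. So $g-r\geq\frac12\dim V_0$ always, and $g-r\geq\dim V_0$ unless $V_0$ is of real type.

In case (a) the two Hodge numbers of $V$ differ. Thus $V\neq\overline V$, and $2c(V)+1\leq\dim V\leq g-r$.

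In case (b), the domain is an open set of maximal isotropic subspaces $V_0^{1,0}\subset\bC^{2n}$. Those containing a given non-zero isotropic vector $u$ have codimension $n-1$. Taking $\eta=u\otimes v$ with $u\in V_0^{1,0}$ gives $c(V)\leq n-1$. Since $V_0$ is quaternionic, $g-r\geq2n$.

In case (c), conjugate so that $k\leq(p+1)/2$. The domain is the ball of negative lines $\ell\subset\bC^{p+1}$, and one of the two Hodge summands of $V_0$ is $\ell\wedge\bigwedge^{k-1}\ell^\perp$. Let $u$ be the decomposable vector of a $k$-plane containing $\ell_x$. It stays in this summand as long as $\ell$ stays in the $k$-plane, which is a condition of codimension $p+1-k$. Taking $\eta$ to be $u\otimes v$ or its conjugate gives $c(V)\leq p+1-k$. If $2k<p+1$ or $(k,p)=(2,3)$, then $V_0$ is not of real type, and
$$g-r\geq\tbinom{p+1}{2}\geq2p-1\geq2c(V)+1.$$
If $2k=p+1$ and $k\geq3$, then $g-r\geq\frac12\binom{2k}{k}\geq2k+1\geq2c(V)+1$.
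\end{proof}

We record a standard compactness statement.

\begin{lemma}\label{Limit}
Let $X_n\to X$ in $\cT_g$, and let $\pi_n:X_n\to Y_n$ be holomorphic maps of degree at least two onto surfaces of genus at least two. Then there is a holomorphic map $\pi:X\to Y$ of degree at least two such that $\pi^*H^1(Y,\bQ)=\pi_n^*H^1(Y_n,\bQ)$ for infinitely many $n$.
\end{lemma}

\begin{proof}
The degrees and the numbers of branch points are bounded. A short geodesic on $Y_n$ would give an essential annulus of large modulus without branch points, and this would lift to an essential annulus of large modulus in $X_n$. So a subsequence of the $Y_n$ converges in moduli space. The maps do not increase hyperbolic distances, so a further subsequence converges uniformly to a holomorphic map $\pi$. The maps $\pi_n$ in this subsequence are eventually homotopic to $\pi$.
\end{proof}

\begin{proposition}\label{Key}
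Let $g\geq4$ and $r\leq(g+1)/2$, and let $V$ be a factor that does not descend. Then $\dim\cM\leq r+g+c(V)$. If $g=4$, then $\dim\cM\leq r+3+c(V)$.
\end{proposition}

\begin{proof}
Assume that the inequality fails. We prove that $V$ descends. Call $x=(X,\omega)\in\widetilde\cM$ \emph{general} if every rational endomorphism of $H^1$ that preserves the Hodge structure at $x$ preserves it on all of $\widetilde\cM$. The other points lie in countably many proper analytic subsets, so almost every point is general.

Fix a general $x$. Choose $\eta$ and a component $Z$ of $Z(\eta)$ through $x$ as in the definition of $c(V)$. The fibers of $\widetilde\cM\to\cT_g$ have dimension at most $r$, because $\omega$ lies in the $r$-dimensional space $T^{1,0}$. Near a generic point of $Z$, the image of $Z$ is therefore a submanifold $B\subset\cT_g$ with
$$\dim B\geq\dim\cM-c(V)-r.$$
With $A=T$ and $A'=T^\perp$, it is a split isoperiodic family, since $\dim T^\perp=2(g-r)\geq g-1$. Theorem \ref{Isoperiodic} now provides a covering at a dense set of points of $Z$. The base has genus at least two, because it carries $\eta$ and $T^{1,0}$. By Lemma \ref{Limit}, there is a map $\pi:X\to Y$ of degree at least two such that $S=\pi^*H^1(Y,\bQ)$ satisfies $T_\bC+\bC\eta\subset S_\bC$. In particular $\omega$ is a pullback, so $\pi$ is a translation covering.

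Let $P$ be the projection onto $S$ along $S^\perp$. It is rational and self-adjoint, and it preserves the Hodge structure everywhere because $x$ is general. Its conjugates by the monodromy have the same three properties. They also have the same denominator and the same value of $\operatorname{tr}P^2$. The trace form is positive definite on self-adjoint endomorphisms preserving the Hodge structure at $x$, so there are only finitely many conjugates. Hence $S$ is invariant under $G$. Since $S_\bC$ is stable under conjugation and contains $\eta$, it meets $V$ non-trivially. As $V$ is irreducible, $V\subset S_\bC$.
\end{proof}

\begin{lemma}\label{Inherit}
If a factor $V$ descends, then $\cM$ is a locus of covers of an affine manifold $\cM'$ in genus $h$, where $2\leq h<g$. Every Lyapunov exponent of $V$ is an exponent of $\cM'$.
\end{lemma}

\begin{proof}
Choose $(X,\omega)$ with dense orbit, such that a covering $\pi$ as in the definition exists and almost every rotation of $(X,\omega)$ is Oseledets generic for $V$. The genus of $Y$ is at least two, because $\pi^*H^1(Y,\bC)$ contains $V$ as well as $\omega$ and $\overline\omega$. Let $\cM'$ be the orbit closure of $(Y,\omega_Y)$.

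Every saddle connection of $Y$ lifts to a chain of saddle connections of $X$. So if a sequence in the orbit of $(X,\omega)$ converges in its stratum, then the corresponding surfaces in $\cM'$ stay in a compact set. Passing to the limit shows that $\cM$ is a locus of covers of $\cM'$.

By \cite{CE}, almost every rotation of $(Y,\omega_Y)$ is Oseledets generic for $\cM'$. The map $\pi^*$ commutes with the cocycle and multiplies Hodge norms by a constant. The second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Inequality}]
We have $\rank\cM+\rel\cM=\dim\cM-r$. So the inequality follows from Proposition \ref{Key} and Lemma \ref{Codim}. Equality is attained in Example \ref{Sharp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BigDim}]
By Theorem \ref{HighRank}, it suffices to prove that $r\leq(g+1)/2$ implies $\dim\cM\leq2g$. Let $V$ be any factor, so that $c(V)\leq g-r$. If $V$ does not descend, then Proposition \ref{Key} gives $\dim\cM\leq2g$. Otherwise, Lemma \ref{Inherit} and \eqref{RH} give
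$$\dim\cM\leq(4h-3)+2g-2-2(2h-2)=2g-1.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Descent}]
By Theorem \ref{LowGenus}, we may assume that $g\geq4$. By Theorems \ref{HighRank} and \ref{Strata}, we have $r\leq(g+1)/2$. Let $V$ be a factor with a zero exponent. If $V$ descends, then Lemma \ref{Inherit} gives the conclusion. Otherwise, Proposition \ref{Key} and Lemma \ref{Codim} give
$$\dim\cM\leq r+g+\frac{g-r-1}{2}=\frac{3g+r-1}{2}\leq\frac{7g-1}{4}.$$
If the Forni subspace is non-trivial, then we can choose $V$ with $c(V)=0$, and the bound becomes $r+g\leq(3g+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Extremal}]
The locus in the statement has dimension $2+(2g-10)$, and it has zero exponents. Conversely, let $\dim\cM\geq2g-8$. We have $(7g-1)/4<2g-8$ for $g\geq32$, and $(3g+1)/2<2g-8$ for $g\geq18$. So Theorem \ref{Descent} applies. Apply Lemma \ref{Inherit} repeatedly to the base. We find that $\cM$ is a locus of covers, of some degree $e\geq2$, of an affine manifold $\cM'$ in genus $h$ that has a zero exponent and on which no factor with a zero exponent descends. By Theorem \ref{LowGenus}, $h\geq3$.

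If $h\geq5$, then $\dim\cM'\leq(7h-1)/4$ by the previous proof, and \eqref{RH} gives
\begin{equation}\label{BaseGenus}
\dim\cM\leq2g-\frac{9h-7}{4}<2g-9.
\end{equation}
If $h=4$, then $\cM'$ has rank one or two. By Lemma \ref{Codim}, a factor with a zero exponent has $c(V)\leq1$ or $c(V)=0$, respectively. Proposition \ref{Key} gives $\dim\cM'\leq5$, and \eqref{RH} gives $\dim\cM\leq2g-9$.

Hence $h=3$, and $\cM'$ is the orbit of the Eierlegende Wollmilchsau. Now \eqref{RH} reads $\dim\cM\leq2g-4e$. Thus $e=2$ and $\dim\cM=2g-8$. There are $2g-10$ branch points, and equality in \eqref{RH} forces them to vary independently.
\end{proof}

\begin{proof}[Proof of Corollary \ref{FiniteList}]
Let $\dim\cM\geq2g-k$. If no factor with a zero exponent descends, then $2g-k\leq(7g-1)/4$, so $g<4k$. Otherwise, take $\cM'$ as in the previous proof. By the first inequality in \eqref{BaseGenus}, its genus is bounded in terms of $k$. Only finitely many strata are therefore involved.

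In a fixed stratum, every sequence of distinct affine manifolds has a subsequence that lies in, and equidistributes in, a single affine manifold \cite{EMM}. Lyapunov exponents are continuous along such a subsequence \cite{BEW}. So each stratum has only finitely many maximal affine manifolds with a zero exponent, and these form the list.
\end{proof}

\section{Isoperiodic Deformations}\label{IsoSect}

Let $B$ be a split isoperiodic family in genus $g\geq4$. Write
$$\cA=A_\bC\cap H^{1,0}(X_b),\qquad\cB=A'_\bC\cap H^{1,0}(X_b).$$
Then $H^0(K)=\cA\oplus\cB$, $\ \eta\in\cB$, and $\dim\cB\geq(g-1)/2$. In particular, $\dim\cB\geq2$.

\begin{convention}
It suffices to find one point with the required covering in each open subset of $B$. We therefore shrink $B$ freely. We assume that the multiplicities of the zeros of $\eta$ are constant, and that the sets and the dimensions of the spaces introduced below do not depend on $b$. We also assume that the $X_b$ are all hyperelliptic, all trigonal, or all neither.
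\end{convention}

Let $\Sigma$ be the set of zeros of $\eta$. Divide it into four parts.
\begin{itemize}
\item $D_m$ is the set of multiple zeros.
\item $D_\cA$ is the set of simple zeros at which every form in $\cA$ vanishes.
\item $D_\cB$ is the set of simple zeros at which every form in $\cB$ vanishes.
\item $D_0$ is the set of remaining simple zeros.
\end{itemize}
The sets $D_\cA$ and $D_\cB$ are disjoint, because the canonical system has no base points. Moreover,
\begin{equation}\label{Degree}
2|D_m|+|D_\cA|+|D_\cB|+|D_0|\leq2g-2.
\end{equation}

Consider a holomorphic path $b(s)$ in $B$, and a multivalued primitive $z$ of $\eta$ that depends holomorphically on $s$. Let $u_y(s)$ be a value of $z$ at $y\in\Sigma$. Since the periods of $\eta$ are constant, the \emph{velocity} $c_y=u_y'$ does not depend on the branch. Let $\cC\subset\bC^\Sigma$ be the space of all velocity vectors at $b$. It contains the constant vectors, which come from changing the primitive. Periods are local coordinates on strata, so
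$$\dim\cC=\dim B+1.$$
For $D\subset\Sigma$, let $\cC(D)$ be the space of vectors in $\cC$ supported on $D$.

Away from the zeros, let $\partial$ be the lift of $d/ds$ to the total space of the family that satisfies $\partial z=0$. It is single-valued. Near a zero $y$ of order $m$, choose a coordinate $x$ with $z=u_y+x^{m+1}$. For a holomorphic function $f(x,s)$, we have
\begin{equation}\label{Local}
\partial f=\frac{\partial f}{\partial s}-c_y\,\frac{df}{\eta},
\end{equation}
where $df$ is taken along the fiber. The next lemma is a form of the Rauch variational formula.

\begin{lemma}\label{Rauch}
Let $\alpha(s)$ be a holomorphic family of holomorphic one-forms, and let $\beta\in H^0(K)$. Then, with a universal sign,
$$\Big\langle\frac{d[\alpha]}{ds},[\beta]\Big\rangle=\pm2\pi i\sum_{y\in\Sigma}c_y\Res_y\frac{\alpha\beta}{\eta}.$$
Consequently, all $c\in\cC$, $\alpha\in\cA$ and $\beta\in\cB$ satisfy
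\begin{equation}\label{Relation}
\sum_{y\in\Sigma}c_y\Res_y\frac{\alpha\beta}{\eta}=0.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be a primitive of $\alpha$. Then $\partial F$ is a multivalued meromorphic function whose periods are those of $d[\alpha]/ds$. By \eqref{Local}, its polar part at $y$ is that of $-c_y\alpha/\eta$. The first formula is the Riemann bilinear relation for $d(\partial F)$ and $\beta$. If $\alpha(s)\in\cA$, then $d[\alpha]/ds$ lies in $A_\bC$, which is orthogonal to $\cB$.
\end{proof}

\begin{lemma}\label{Covering}
Let $\cD$ be either $\cA$ or $\cB$, and assume that $\cC(D_\cD)\neq0$. Then there is a ramified holomorphic map $\pi:X_b\to Y$ such that $\eta$ and all forms in $\cD$ are pullbacks of holomorphic forms on $Y$.
\end{lemma}

\begin{proof}
The space $\cD$ contains a form not proportional to $\eta$, so $D_\cD\neq\Sigma$. Normalize $z$ to vanish at a zero outside $D_\cD$. By assumption, the map $b\mapsto(u_y)_{y\notin D_\cD}$ has constant rank and is not an immersion. Choose a non-constant path $b(s)$ in one of its fibers, starting at the given point. Its velocity vectors are supported on $D_\cD$.

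Let $\alpha(s)\in\cD$. Then $\alpha/\eta$ is holomorphic at the points of $D_\cD$. By Lemma \ref{Rauch}, $d[\alpha]/ds$ is orthogonal to $H^{1,0}$, so it lies in $H^{1,0}$, and hence in $\cD$. Therefore $\cD$ is a constant subspace of cohomology along the path.

Now take $\alpha(s)\in\cD$ with constant class, and let $F$ be a primitive. The function $\partial F$ is single-valued, and it has no poles by \eqref{Local}. So it is constant on each fiber. It follows that $f=\alpha/\eta=dF/dz$, written as a function of $z$ on a small disc, does not depend on $s$.

Let $L$ be the field generated by all of these functions $f$ and their derivatives with respect to $z$. It does not depend on $s$, it contains a non-constant function, and it is a subfield of $\bC(X_{b(s)})$ for every $s$. So it is the function field of a fixed curve $Y$, and we obtain maps $\pi_s:X_{b(s)}\to Y$. For non-constant $f$ we have $\eta=df/(df/dz)$. Thus $\eta$ is the pullback of a fixed form on $Y$, and so is each $\alpha=f\eta$. These forms are holomorphic because their pullbacks are.

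The degree of $\pi_s$ is a ratio of areas, so it is constant. By the Riemann--Hurwitz formula, the total ramification is constant too. If it were zero, then the $X_{b(s)}$ would represent only countably many points of $\cT_g$, which is impossible for a non-constant path.
\end{proof}

\begin{corollary}\label{BasePoints}
If $\cC(D_\cA)\neq0$, then the conclusion of Theorem \ref{Isoperiodic} holds at $b$. If $\cC(D_\cB)\neq0$, then $|D_\cB|\leq4$, and $|D_\cB|\leq2$ when $g$ is even.
\end{corollary}

\begin{proof}
The first claim is Lemma \ref{Covering} for $\cD=\cA$. For the second claim, take $\cD=\cB$, and let $h$ be the genus of $Y$. Then $h\geq\dim\cB\geq(g-1)/2$. The total ramification of $\pi$ is positive and at most $2g+2-4h$, so $h\leq g/2$. Hence $h=\dim\cB=\lfloor g/2\rfloor$ and $\cB=\pi^*H^0(K_Y)$. The common zeros of $\cB$ are then ramification points of $\pi$, and there are at most $2g+2-4h$ of them.
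\end{proof}

\section{Counting Conditions on the Velocities}\label{CountSect}

By Corollary \ref{BasePoints}, we may assume throughout this section that $\cC(D_\cA)=0$. To prove Theorem \ref{Isoperiodic}, we must show that $\dim\cC\leq g+1$, and that $\dim\cC\leq4$ when $g=4$.

\subsection{Hyperelliptic and Trigonal Curves}

\begin{lemma}\label{LowGonality}
If the $X_b$ are hyperelliptic, then $\dim B\leq g-1$. If $g\geq5$, the $X_b$ are trigonal, and $\eta$ has a multiple zero, then $\dim B\leq g$.
\end{lemma}

\begin{proof}
Let $e=2$ or $e=3$ be the gonality. The pencil of degree $e$ is unique and varies holomorphically. Let $\widehat B$ be the manifold of triples $(b,z,\varphi)$, where $z$ is a primitive of $\eta$ and $\varphi:X_b\to\bP^1$ has degree $e$. Then $\dim\widehat B=\dim B+4$. By \eqref{Local}, a tangent vector to $\widehat B$ determines a holomorphic section
$$\eta\,\partial\varphi\in H^0(K\otimes\varphi^*T_{\bP^1}).$$
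This line bundle has degree $2g-2+2e$, so its space of sections has dimension $g-1+2e$.

We claim that the resulting linear map is injective at a generic point. Otherwise, we can integrate a vector field in its kernel to obtain a non-constant path on which $\varphi$, as a function of $z$, does not depend on $s$. The function $d\varphi/dz$ does not lie in $\bC(\varphi)$, since $\eta$ is not pulled back from $\bP^1$. As $e$ is prime, $\varphi$ and $d\varphi/dz$ generate the function field. So the surfaces on the path are all isomorphic, and $b(s)$ is constant. The path then only adds a constant $a(s)$ to $z$ and composes $\varphi$ with a M\"obius transformation. The equation $\partial\varphi=0$ says that $a'(s)\,d\varphi/dz\in\bC(\varphi)$. This forces $a$ to be constant, and then the M\"obius transformation is constant as well. The contradiction proves the claim.

Thus $\dim B\leq g+2e-5$, which settles the hyperelliptic case. At a multiple zero $y$, formula \eqref{Local} shows that the $1$-jet of $\eta\,\partial\varphi$ is a multiple of the $1$-jet of $d\varphi$. The line bundle is very ample, so the linear map is not surjective. For $e=3$ this gives $\dim B\leq g$.
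\end{proof}

\subsection{Kneser's Theorem}

For subspaces $U,W\subset\bC^n$, let $UW$ be the span of the coordinatewise products of their elements. A subspace has \emph{full support} if no coordinate vanishes on it. It is \emph{indecomposable} if it is not a direct sum of two non-zero subspaces supported on disjoint sets of coordinates. The following is the case of trivial stabilizer in \cite[Thm.\ 3.3]{MZ}, which holds over any field.

\begin{theorem}[\cite{MZ}]\label{Kneser}
If $U$ and $W$ have full support and $UW$ is indecomposable, then $\dim UW\geq\dim U+\dim W-1$.
\end{theorem}

At each $y\in D_0$, choose a local coordinate with $\eta=x\,dx$, and use it to evaluate one-forms. Then $\Res_y(\alpha\beta/\eta)=\alpha(y)\beta(y)$. The restrictions of $\cA$ and $\cB$ to $D_0$ have full support. Let $\Pi\subset\bC^{D_0}$ be their product, and let $\Pi^\perp$ be its annihilator. Partition $D_0$ into \emph{blocks} $P$ so that $\Pi=\bigoplus_P\Pi_P$, where each $\Pi_P\subset\bC^P$ is indecomposable. Then $\Pi^\perp=\bigoplus_P\Pi_P^\perp$. We regard each block as a reduced divisor, and define its \emph{excess} by
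$$\varepsilon(P)=\dim\Pi_P^\perp-\frac{|P|}{2}.$$

\begin{lemma}\label{Blocks}
Assume that $g\geq5$ and that $X_b$ is not hyperelliptic. If $\varepsilon(P)>0$, then one of the following holds.
\begin{itemize}
\item[(i)] $P=\Sigma$ has $2g-2$ points, and $\varepsilon(P)\leq1$.
\item[(ii)] $|P|=2g-3$, or $X_b$ is trigonal and $|P|=2g-5$.
\item[(iii)] $X_b$ is a smooth plane quintic, and $P$ is cut out by a line.
\item[(iv)] $X_b$ is trigonal, and $P$ is a fiber of the pencil of degree three.
\end{itemize}
In cases (ii)--(iv), $\varepsilon(P)\leq\frac12$.
\end{lemma}

\begin{proof}
By Riemann--Roch, the restriction of $H^0(K)=\cA+\cB$ to $P$ has dimension $|P|+1-h^0(P)$. Theorem \ref{Kneser}, applied to the restrictions of $\cA$ and $\cB$ to $P$, gives $\dim\Pi_P\geq|P|-h^0(P)$. Since $\Pi_P\neq0$, we get
$$\dim\Pi_P^\perp\leq\min\big(h^0(P),\,|P|-1\big).$$
So positive excess implies $h^0(P)\geq2$ and $h^0(P)>|P|/2$.

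The form $\eta$ vanishes on $P$, so $h^0(K-P)\geq1$. If $h^0(K-P)=1$, then $h^0(P)=|P|-g+2$. This forces $|P|\geq2g-3$, and we are in case (i) or (ii).

If $h^0(K-P)\geq2$, then Clifford's theorem gives $|P|=2h^0(P)-1$, so $\varepsilon(P)\leq\frac12$. One of $P$ and $K-P$ has degree at most $g-1$, and it defines a linear system of dimension $k\geq1$ and degree $2k+1$. By Clifford's theorem again, this system has no base points. If $k=1$, then we are in case (ii) or (iv). If $k\geq2$, then the system is birational, since a map of odd degree greater than one onto its image would require $3k\leq2k+1$. Castelnuovo's bound \cite[Ch.\ III]{ACGH} gives $g\leq k+3$ when $k\geq3$, contradicting $2k+1\leq g-1$. When $k=2$, we get $g=6$ and case (iii).
\end{proof}

There may be many blocks of type (iv). Abel's theorem supplies the conditions needed to compensate for them.

\begin{lemma}\label{Abel}
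Assume that $g\geq5$, that the $X_b$ are trigonal, and that all zeros of $\eta$ are simple. If there are $j\geq1$ blocks of type (iv), then the restriction of $\cC(D_0\cup D_\cA\cup D_\cB)=\cC$ to $D_0$ has codimension at least $j-1$ in $\Pi^\perp$.
\end{lemma}

\begin{proof}
The restriction lies in $\Pi^\perp$ by \eqref{Relation}. Let $P$ and $P'$ be blocks of type (iv), and continue them along a path $b(s)$ as fibers of the trigonal pencil. By Abel's theorem, the sum of $z$ over the first fiber differs from the sum over the second by a period of $\eta$. This difference is constant in $s$. Differentiate it at $s=0$. Since $dz$ vanishes on $P\cup P'$, the motion of the points along the surface does not contribute, and we obtain
$$\sum_{y\in P}c_y=\sum_{y\in P'}c_y.$$
The constant vector lies in $\cC$, so its restriction lies in $\Pi^\perp=\bigoplus_P\Pi_P^\perp$. Hence the indicator vector of every block lies in $\Pi^\perp$. The $j-1$ displayed conditions are therefore independent on $\Pi^\perp$.
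\end{proof}

\subsection{Genus at Least Five}

\begin{proof}[Proof of Theorem \ref{Isoperiodic} for $g\geq5$]
By Lemma \ref{LowGonality}, we may assume that the $X_b$ are not hyperelliptic, and that all zeros of $\eta$ are simple if they are trigonal.

The subspace $\cC(D_0\cup D_\cA\cup D_\cB)$ has codimension at most $|D_m|$ in $\cC$. The residues in \eqref{Relation} vanish on $D_\cA\cup D_\cB$, so the restriction of this subspace to $D_0$ lies in $\Pi^\perp$. The kernel of the restriction is $\cC(D_\cA\cup D_\cB)$. Write
$$\dim\cC(D_\cA\cup D_\cB)=\frac{|D_\cA|+|D_\cB|}{2}+\varepsilon_0,$$
and write the dimension of the image as $|D_0|/2+\varepsilon_1$. By \eqref{Degree},
\begin{equation}\label{Total}
\dim\cC\leq g-1+\varepsilon_0+\varepsilon_1.
\end{equation}

We first bound $\varepsilon_0$. Since $\cC(D_\cA)=0$, the kernel embeds in $\bC^{D_\cB}$. If also $\cC(D_\cB)=0$, then it embeds in $\bC^{D_\cA}$ as well, and $\varepsilon_0\leq0$. Otherwise, Corollary \ref{BasePoints} gives $\varepsilon_0\leq|D_\cB|/2\leq2$.

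Next we bound $\varepsilon_1$. It is at most the sum of the excesses of the blocks, less the correction in Lemma \ref{Abel}. After this correction, the blocks of type (iv) together contribute at most $j/2-(j-1)\leq\frac12$. There is at most one block of type (i) or (ii), and there are at most two of type (iii). A count of degrees shows that $\varepsilon_1>\frac12$ is possible in only three cases:
\begin{itemize}
\item there is a block of type (i),
\item there are two blocks of type (iii), or
\item there is one block with $2g-5$ points and one of type (iv).
\end{itemize}
In each of these cases $\varepsilon_1\leq1$ and $D_0=\Sigma$, so $\varepsilon_0=0$.

Thus $\varepsilon_0+\varepsilon_1\leq\frac52$ in all cases. Since $\dim\cC$ is an integer, \eqref{Total} gives $\dim\cC\leq g+1$.
\end{proof}

\subsection{Genus Four}

\begin{proof}[Proof of Theorem \ref{Isoperiodic} for $g=4$]
By Lemma \ref{LowGonality}, we may assume that the $X_b$ are not hyperelliptic. Suppose that $\dim\cC\geq5$. Then $\eta$ has five or six zeros.

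If there are five, then $\cC=\bC^\Sigma$. Relation \eqref{Relation} forces $D_0=\emptyset$, and $\cC(D_\cA)=0$ forces $D_\cA=\emptyset$. So the four simple zeros lie in $D_\cB$, which contradicts Corollary \ref{BasePoints}.

If there are six, then they are simple, and $\cC$ has codimension at most one in $\bC^\Sigma$. Hence $|D_\cA|\leq1$, and $|D_\cB|\leq2$ by Corollary \ref{BasePoints}. So $D_0$ is non-empty, and $\Pi\neq0$. By \eqref{Relation}, $\Pi$ is a line and $\cC$ is its annihilator in $\bC^\Sigma$. In particular $\cC$ contains $\bC^{D_\cA}$, so $D_\cA=\emptyset$ and $|D_0|\geq4$. Since their product is a line, the restrictions of $\cA$ and $\cB$ to $D_0$ are both lines. So some four points impose at most two conditions on $H^0(K)$, and they move in a net. By Clifford's theorem, this is impossible on a non-hyperelliptic curve of genus four.
\end{proof}

\section{Examples}

The first example shows that Theorem \ref{Inequality} is sharp.

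\begin{example}\label{Sharp}
Let $h\geq2$. Let $\cM$ be a component of the locus of pairs $(X,\omega)$, where $X$ is a double cover of a genus $h$ curve $C$ branched at four points, and $\omega$ is anti-invariant with simple zeros. This is a locus of holonomy double covers of the stratum $\mathcal{Q}(2^{2h},-1^4)$. We have
$$g=2h+1,\qquad r=h+1=\frac{g+1}{2},\qquad\dim\cM=4h+2.$$
So $\rank\cM+\rel\cM=g+h$. Any factor $V$ lies in $H^1(C,\bC)$, and therefore its smaller Hodge number is at most $h$. It does not descend. Indeed, the proof of Proposition \ref{Key} shows that the cohomology of the base of a covering of a general surface is $G$-invariant. It would thus contain both $T$ and $V$, so the base would have genus greater than $(g+1)/2$, contrary to the Riemann--Hurwitz formula. Hence equality holds in Theorem \ref{Inequality}.
\end{example}

The second example limits how far Theorem \ref{Descent} can be improved.

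\begin{example}\label{Triple}
Let $h\geq2$. Let $\cM$ be a component of the locus of cyclic triple covers of surfaces in the principal stratum in genus $h$, branched at three arbitrary regular points with equal local monodromies. Then
$$g=3h+1,\qquad\dim\cM=(4h-3)+3=\frac{4(g-1)}{3}.$$
By the Chevalley--Weil formula, each non-trivial eigenspace of the deck group has Hodge numbers $h$ and $h+1$. Since these differ, there are zero exponents \cite{FMZ}. A generic surface in the principal stratum is primitive, and the primitive quotient of a translation surface is unique when its genus is at least two \cite{MollerPP}. As three is prime, a generic surface in $\cM$ has no other translation covering of degree greater than one. The principal stratum has no zero exponents. So $\cM$ is not a locus of covers of any affine manifold with a zero exponent.
\end{example}

\begin{thebibliography}{99}

\bibitem{AWgem} P.~Apisa and A.~Wright, \emph{Generalizations of the Eierlegende-Wollmilchsau}, Camb. J. Math. 10 (2022).

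\bibitem{AW} P.~Apisa and A.~Wright, \emph{High rank invariant subvarieties}, Ann. of Math. 198 (2023).

\bibitem{AC} E.~Arbarello and M.~Cornalba, \emph{Footnotes to a paper of Beniamino Segre}, Math. Ann. 256 (1981).

\bibitem{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of Algebraic Curves, Vol. I}, Springer, 1985.

\bibitem{Aulicino} D.~Aulicino, \emph{Affine manifolds and zero Lyapunov exponents in genus $3$}, Geom. Funct. Anal. 25 (2015).

\bibitem{ABN} D.~Aulicino, F.~Benirschke and C.~Norton, \emph{A zero Lyapunov exponent in genus $3$ implies the Eierlegende Wollmilchsau}, arXiv:2203.00841.

\bibitem{AN} D.~Aulicino and C.~Norton, \emph{Shimura--Teichm\"uller curves in genus $5$}, J. Mod. Dyn. 16 (2020).

\bibitem{AEM} A.~Avila, A.~Eskin and M.~M\"oller, \emph{Symplectic and isometric $\mathrm{SL}(2,\bR)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).

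\bibitem{Bainbridge} M.~Bainbridge, \emph{Euler characteristics of Teichm\"uller curves in genus two}, Geom. Topol. 11 (2007).

\bibitem{BGN} M.~\'A.~Barja, V.~Gonz\'alez-Alonso and J.~C.~Naranjo, \emph{Xiao's conjecture for general fibred surfaces}, J. Reine Angew. Math. 739 (2018).

\bibitem{BEW} C.~Bonatti, A.~Eskin and A.~Wilkinson, \emph{Projective cocycles over $\mathrm{SL}(2,\bR)$ actions: measures invariant under the upper triangular group}, Ast\'erisque 415 (2020).

\bibitem{CE} J.~Chaika and A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).

\bibitem{CGT} C.~Ciliberto, G.~van der Geer and M.~Teixidor i Bigas, \emph{On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. 1 (1992).

\bibitem{Deligne} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete Groups in Geometry and Analysis, Birkh\"auser, 1987.

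\bibitem{EM} A.~Eskin and M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\bR)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).

\bibitem{EMM} A.~Eskin, M.~Mirzakhani and A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\bR)$ action on moduli space}, Ann. of Math. 182 (2015).

\bibitem{FilipSS} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).

\bibitem{FilipAlg} S.~Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).

\bibitem{FilipZero} S.~Filip, \emph{Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017).

\bibitem{Forni02} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).

\bibitem{Forni06} G.~Forni, \emph{On the Lyapunov exponents of the Kontsevich--Zorich cocycle}, in Handbook of Dynamical Systems, Vol. 1B, Elsevier, 2006.

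\bibitem{FMZ} G.~Forni, C.~Matheus and A.~Zorich, \emph{Zero Lyapunov exponents of the Hodge bundle}, Comment. Math. Helv. 89 (2014).

\bibitem{GH} J.~Grivaux and P.~Hubert, \emph{Loci in strata of meromorphic differentials with fully degenerate Lyapunov spectrum}, arXiv:1307.3481.

\bibitem{MZ} D.~Mirandola and G.~Z\'emor, \emph{Critical pairs for the product Singleton bound}, IEEE Trans. Inform. Theory 61 (2015); arXiv:1501.06419.

\bibitem{MollerPP} M.~M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006).

\bibitem{MollerST} M.~M\"oller, \emph{Shimura and Teichm\"uller curves}, J. Mod. Dyn. 5 (2011).

\bibitem{Trevino} R.~Trevi\~no, \emph{On the non-uniform hyperbolicity of the Kontsevich--Zorich cocycle for quadratic differentials}, Geom. Dedicata 163 (2013).

\end{thebibliography}

\end{document}
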